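\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fp}{\mathfrak{p}}

\begin{document}

\title{Decoding Hermitian codes up to the minimum distance}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Hermitian codes of any fixed rate can be decoded in
polynomial time up to asymptotically their full minimum distance, as
soon as the error values are slightly unpredictable. The same holds, in
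every characteristic, for all algebraic geometric codes whose length is
large compared with the genus.
\end{abstract}

\section{Introduction}

Yang and Kumar \cite{YK} found the minimum distance $d$ of the Hermitian
one-point codes, and Homma and Kim \cite{HK} that of the two-point
codes. Park \cite{Park} derived the two-point formulas from the shift
bound (see also Beelen \cite{Beelen}) and noted that majority decoding
\cite{FR},\cite{Duursma} then reaches $d/2$. For arbitrary errors this is
the limit of unique decoding. A typical error of weight not far below
$d$, however, still leaves the transmitted word as the nearest codeword.
Our aim is to find that codeword in polynomial time.

We show that a Hermitian code of length $n$ corrects $\alpha$ arbitrary
errors, $\beta$ erasures and $\tau$ errors with random values, except
with probability $\exp(-n^{1/7})$, whenever
\[
2\alpha+\beta+\tau\le d-O(n/\ln\ln n).
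\]
So an error with a random value costs as little as an erasure, although
its position is unknown. No decoder can reach $2\alpha+\beta+\tau=d$.
The positions are arbitrary, and the $\alpha$ errors may be chosen after
the random ones have been seen. The random values need be neither
uniform nor independent: for a loss of $\varepsilon n$ it is enough that
each has $O(1/\varepsilon)$ bits of min-entropy given the others. The
underlying theorem holds for every curve, every divisor and every
characteristic.

The Guruswami--Sudan algorithm \cite{GS} decodes algebraic geometric
codes up to the Johnson radius. Power decoding \cite{NB},\cite{PRS} is
designed for random errors, but it has the same radius unless several
codewords are interleaved \cite{PRB}. Mixtures of arbitrary and random
errors were studied for Reed--Solomon codes and their interleaved and
folded versions by Brakensiek, Chen, Dhar and Zhang \cite{BCDZ}.
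Recently Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ},
starting from an idea of Naskr\k{e}cki, list decoded Reed--Solomon codes
in large characteristic up to capacity; see also \cite{Jer},\cite{HKS}.
They interpolate a differential equation for the message and solve it,
using that the characteristic exceeds the degree of the message. This
condition fails for Hermitian codes of fixed rate. In small
characteristic the conclusion fails as well, since lists can have
superpolynomial size just past the Johnson radius \cite{AGG},\cite{Zhu}.
Particular one-point codes that reach list decoding capacity are
constructed in \cite{OneP}.

We keep the interpolation of \cite{BCPZZ}, with weighted monomials as in
\cite{HKS}, and Lemma \ref{count} is a version of their count. On a
curve the interpolation polynomials are sections of a bundle of jet
differentials in the sense of Green and Griffiths \cite{GG}. Bundles of
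rank two were related to decoding by Johnsen \cite{Johnsen}. What is new
is that no differential equation has to be solved. We prove that a power
of $Y-f$, where $f$ is the message, is a linear combination of the
interpolation polynomials over the function field. The proof has two
steps. For generic error values, a suitable term of the
Harder--Narasimhan filtration does not depend on the values, and
multiplication by functions of small degree then eliminates all
derivatives. To pass to the actual values we erase one small block of
positions at a time, much as in stability arguments in learning theory.

The result is asymptotic and the constants are far from practical. It
gives nothing when $d$ is below the error term, and so nothing for the
Hermitian codes whose distance is of the order of the genus.

Section 2 defines the bundles and the decoder. The results are stated in
Section 3. Section 4 treats generic errors, and Section 5 treats random
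errors and proves the theorems. The Appendix compares the decoding
radius with earlier ones.

\section{Differential polynomials and the decoder}

Let $X$ be a smooth projective geometrically irreducible curve of genus
$g$ over a finite field $\F$. Let $D=P_1+\cdots+P_n$ be a sum of distinct
rational points, and let $G$ be a divisor with support disjoint from $D$
and $0\le\deg G<n$. The code $C(D,G)$ consists of the vectors
$(f(P_1),\ldots,f(P_n))$ with $f\in L(G)$. Its designed distance is
$d^*=n-\deg G$. By the Riemann--Roch theorem and the Singleton bound, a
nonzero code has $d^*\le d\le d^*+g$.

Fix an algebraically closed field $\Omega$ of infinite transcendence
degree over $\Fb$. Let $K$ be $\F$ or $\Omega$, and put $F=K(X)$. A
\emph{word} is an element of $(K\cup\{*\})^n$, where $*$ marks an
erasure.

A vector bundle $\cE$ has slope
$\mu(\cE)=\deg\cE/\operatorname{rank}\cE$. Over $\Omega$ it has a
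Harder--Narasimhan filtration, whose quotients are semistable with
decreasing slopes \cite[Section 1.3]{HL}. We call these the slopes of
$\cE$ and write $\mu_{\min}(\cE)$ for the smallest. Let $\cE^{\ge\sigma}$
be the term of the filtration formed by the slopes that are at least
$\sigma$. We identify a subbundle with its generic fibre. The following
facts are standard and hold in every characteristic.
\begin{itemize}
\item[(H1)] A morphism $\cE\to\cE'$ maps $\cE^{\ge\sigma}$ into
$\cE'^{\ge\sigma}$. Twisting by a divisor adds its degree to all slopes.
\item[(H2)] A nonzero quotient bundle of $\cE$ has slope at least
$\mu_{\min}(\cE)$. If $\cE/\cE^{\ge\sigma}$ is nonzero, its slope is less
than $\sigma$.
\item[(H3)] If $\mu_{\min}(\cE)\ge2g$, then $\cE$ is generated by its
global sections. Indeed $H^1(\cE(-P))=0$ for every point $P$, by Serre
duality and (H1).
\end{itemize}

Let $x\in\F(X)$ be a separating element, with Hasse derivatives
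$D_x^{(j)}$. For $Q\in F[Y_0,Y_1,\ldots]$ and $h\in F$ put
$Q(h)=Q(h,D_x^{(1)}h,D_x^{(2)}h,\ldots)$. The monomial
$Y^c=\prod Y_j^{c_j}$ has \emph{degree} $|c|=\sum c_j$ and \emph{weight}
$w(c)=\sum jc_j$. Let $m$, $B$, $W$ be integers, to be chosen in Lemma
\ref{count}. Let $M$ be the $F$-span of the monomials of degree at most
$B$ and weight at most $W$, and let $N=\dim M$.

For a place $P$ with local parameter $t$, let $Y_{P,j}$ be the linear
form that represents the operator $h\mapsto D_t^{(j)}(t^{v_P(G)}h)$. The
product rule and the chain rule \cite[Section 5.10]{HKT} give
\begin{equation}\label{triangular}
Y_{P,j}=t^{v_P(G)}(dx/dt)^jY_j+(\text{a combination of }
Y_0,\ldots,Y_{j-1}).
\end{equation}
Let $M_P\subset M$ be the $\cO_P$-span of the monomials in the $Y_{P,j}$
of degree at most $B$ and weight at most $W$. By the same rules, $M_P$
does not depend on $t$, and for almost all $P$ it is spanned by the
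$Y^c$.

\begin{definition}
For $P\in\{P_1,\ldots,P_n\}$ and $v\in K$, let $M_{P,v}$ be the kernel of
the substitution
\[
\varphi_v:M_P\longrightarrow(\cO_P/t^m)[Y_{P,1},Y_{P,2},\ldots],\qquad
Y_{P,0}\longmapsto v-\sum_{j=1}^{m-1}(-t)^jY_{P,j},
\]
where $t\in\F(X)$ is a fixed local parameter. Put $M_{P,*}=M_P$. For a
word $y$, let $\cM^G_y$ be the vector bundle with generic fibre $M$, with
stalk $M_{P_i,y_i}$ at $P_i$ and stalk $M_P$ at every other place. For a
subspace $U\subset M$, the subbundle of $\cM^G_y$ with generic fibre $U$
is written $\cU_y$.
\end{definition}

The construction commutes with extension of constants, and
\begin{equation}\label{sandwich}
t^mM_P\subset M_{P,v}\subset M_P.
\end{equation}

\begin{lemma}\label{local}
Let $Q\in M_P$ and $v\in K$. If $Q\in M_{P,v}$, then $v_P(Q(h))\ge m$ for
all $h\in\cO_P$ with $h(P)=v$. For $K=\Omega$ the converse holds.
\end{lemma}

\begin{proof}
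Taylor's formula $h(P)=\sum_{j\ge0}(-t)^jD_t^{(j)}h$ shows that
$Q(h)\equiv(\varphi_vQ)(h)$ modulo $t^m$, which gives the first claim.
If $\varphi_vQ\ne0$, let $t^iR$ be its term of lowest order in $t$. Here
$i<m$ and $R$ is a nonzero polynomial over $K$. For
$h=v+h_1t+h_2t^2+\cdots$ we get $Q(h)\equiv t^iR(h_1,h_2,\ldots)$ modulo
$t^{i+1}$. Over $\Omega$ this is nonzero for a suitable polynomial $h$.
\end{proof}

\begin{lemma}\label{count}
Let $s\ge25$ be an integer, $m=\lfloor s\ln s\rfloor$ and $B=m+2s+1$.
There is an integer $W\le3s^2$, depending only on $s$, such that
$N\le e^{5s}$ and
\[
\mu(\cM^{G'}_y)\ge-B\deg G'-2gW-3sn
\]
for every word $y$ and every divisor $G'$ of nonnegative degree with
support disjoint from $D$.
\end{lemma}

\begin{proof}
By \eqref{triangular}, the monomials in the $Y_{P,j}$ are triangular with
respect to the $Y^c$. Taking determinants, the bundle with all stalks
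$M_P$ has degree
\[
-\sum_c\bigl(|c|\deg G'+w(c)(2g-2)\bigr)\ \ge\ -N(B\deg G'+2gW).
\]
Monomials in $Y_1,Y_2,\ldots$ correspond to partitions, the weight being
the size and the degree being the number of parts. Let $\pi(k)$ count the
partitions of size at most $k$. In the image of $\varphi_v$, the
coefficient of $t^i$ has weight at most $W+i$. So the colength of
$M_{P,v}$ in $M_P$ is at most $E(W)=\sum_{i<m}\pi(W+i)$. Write $N(W)$ for
$N$. We look for $W\le3s^2$ with $E(W)\le3sN(W)$.

Put $\theta=e^{-1/s}$, $\Pi=\prod_{j\ge1}(1-\theta^j)^{-1}$ and
$S=\Pi/(1-\theta)=\sum_k\pi(k)\theta^k$. Then
\[
\sum_WE(W)\theta^W\le S\sum_{i<m}e^{i/s}\le Sse^{m/s}\le s^2S.
\]
Give each partition of size $k$ the probability $\theta^k/\Pi$. Its
number of parts $\ell$ has mean
\[
\sum_{j\ge1}\frac1{e^{j/s}-1}\le s+\int_1^\infty\frac{d\xi}{e^{\xi/s}-1}
\le s+s\ln(s+1)\le m+s+2.
\]
There are $\max\{0,B+1-\ell\}$ choices for the exponent of $Y_0$, and so
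$\sum_WN(W)\theta^W\ge sS$. Conjugating partitions, we also have
\[
\sum_WN(W)\theta^W=\sum_{b=0}^B\frac1{1-\theta}\prod_{j=1}^b
\frac1{1-\theta^j}.
\]
Now choose $W$ with probability proportional to $N(W)\theta^W$. The mean
of $E(W)/(sN(W))$ is at most $1$. By the last formula, the mean of $W$ is
at most
\[
\frac\theta{1-\theta}+\sum_{j\ge1}\frac j{e^{j/s}-1}
\le s+\zeta(2)s^2\le2s^2.
\]
Hence some $W$ has $E(W)/(sN(W))+W/s^2\le3$, as required. Finally
$\ln\Pi=\sum_kk^{-1}(e^{k/s}-1)^{-1}\le\zeta(2)s$, so
$N\le(B+1)\theta^{-W}\Pi\le e^{5s}$.
\end{proof}

From now on $m$, $B$, $W$ are as in Lemma \ref{count}, and we assume
\begin{equation}\label{standing}
s\ge25,\qquad n\ge sg,\qquad n\ge e^{7s}.
\end{equation}
Fix a rational point $O$. For a word $y$ over $\F$, let
$I_j=H^0(X,\cM^G_y(jO))$.

\begin{lemma}\label{vanish}
If $h\in L(G)$ agrees with $y$ in $A$ positions and $j<mA$, then $Q(h)=0$
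for all $Q\in I_j$.
\end{lemma}

\begin{proof}
Every $Y_{P,i}(h)$ is regular at $P$. By Lemma \ref{local},
$Q(h)\in L(jO-mD')$, where $D'$ is the sum of the $A$ points of
agreement. This divisor has negative degree.
\end{proof}

We now describe the decoder. Since $n\ge4g+3$, there is a place $\fp$ of
degree $n$ \cite[Section 5.2]{St}. Let $\kappa$ be its residue field,
write $Y=Y_{\fp,0}$, and let $\bar h\in\kappa$ be the residue of $Y(h)$.
The map $h\mapsto\bar h$ is injective on $L(G)$, because $\deg G<n$. On
receiving $y$, do the following for $j=0,1,\ldots,mn$.
\begin{itemize}
\item[(1)] Compute $I_j$ and reduce its elements modulo $\fp$.
\item[(2)] In the $\kappa$-span of the reductions, compute the subspace
$J_j$ of polynomials that involve only $Y$.
\item[(3)] If the monic greatest common divisor of $J_j$ is
$(Y-\bar h)^b$ with $b\ge1$ and $h\in L(G)$, record $h$.
\end{itemize}
The output is a recorded function with the most agreements with $y$.

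As is usual for general curves \cite{GSrep}, the code is given with some
precomputed data that do not depend on $y$. Here these are the matrix of
$h\mapsto\bar h$ and a basis of the space $I_{mn}$ for the completely
erased word, with its reduction at $\fp$ and its expansions modulo $t^m$
at $O$ and the $P_i$. By \eqref{triangular} this space has dimension at
most $N(mn+2W+1)$, and $N\le n$. Steps (1) and (2) are linear algebra. In
step (3), write $b=p^ib'$, where $p$ is the characteristic and
$p\nmid b'$. The coefficient of $Y^{b-p^i}$ is $-b'\bar h^{p^i}$, and it
determines $h$. So the decoder is deterministic and runs in time
polynomial in $n$ and $\log|\F|$.

\section{Bounds for slopes and decoding radius}

Let $T\subset\{1,\ldots,n\}$. We use two kinds of error vectors, both
zero outside $T$.
\begin{itemize}
\item[1.] A vector $z\in\Omega^n$ is \emph{generic on $T$} if the $z_i$,
$i\in T$, are algebraically independent over $\Fb$.
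\item[2.] A random vector $\mathbf e\in\F^n$ is \emph{$s$-diffuse on $T$}
if, for every $i\in T$ and $v\in\F$, the probability of $e_i=v$ given all
the other coordinates is at most $s^{-2}$.
\end{itemize}
For example, independent uniform nonzero values are $s$-diffuse when
$|\F|>s^2$. In the two propositions $K=\Omega$, and \eqref{standing} is
assumed.

\begin{proposition}\label{generic}
For each $T$ there is a subspace $U\subset M$ such that
\begin{itemize}
\item[$1$.] $U$ is graded by degree,
\item[$2$.] $Y_0^b\in U$ for some $b\le B$,
\item[$3$.] $\mu_{\min}(\cU_z)\ge-m\deg G-15sn$ for every $z$ generic on
$T$.
\end{itemize}
\end{proposition}

\begin{proof}
See Section \ref{sec:generic}.
\end{proof}

\begin{proposition}\label{special}
Let $U$ be as in Proposition \ref{generic} and let $\mathbf e$ be
$s$-diffuse on $T$. With probability at least $1-\exp(-e^{-6s}n)$,
\[
\mu_{\min}(\cU_{\mathbf e})\ge-m\deg G-20sn.
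\]
\end{proposition}

\begin{proof}
See Section \ref{sec:main}.
\end{proof}

\begin{theorem}\label{main}
Let $C(D,G)$ be an algebraic geometric code over any finite field, and
let $s\ge25$ be an integer with $n\ge sg$ and $n\ge e^{7s}$. Let
$\mathbf e$ be $s$-diffuse on $T$. With probability at least
$1-\exp(-e^{-6s}n)$ the following holds for all codewords $\mathbf c$
and all words $y$. If $y$ arises from $\mathbf c+\mathbf e$ by changing
$\alpha$ coordinates and erasing $\beta$ coordinates, where
\[
2\alpha+\beta+|T|\le d^*-\frac{22n}{\ln s},
\]
then $\mathbf c$ is the unique codeword nearest to $y$, and the decoder
returns it.
\end{theorem}

\begin{proof}
See Section \ref{sec:main}.
\end{proof}

The decoder is not told $T$, $\alpha$ or the distribution of $\mathbf e$.

\begin{theorem}\label{hermitian}
Let $X$ be the Hermitian curve over $\F_{q^2}$, for a sufficiently large
prime power $q$. Let $C(D,G)$ be a nonzero code on $X$ of length
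$n\ge q^3/2$ and minimum distance $d$, and put
$s=\lfloor(\ln n)/7\rfloor$. Then the conclusion of Theorem \ref{main}
holds, with probability at least $1-\exp(-n^{1/7})$, under the condition
\[
2\alpha+\beta+|T|\le d-\frac{24n}{\ln\ln n}.
\]
For one-point and two-point codes and their duals, the precomputed data
can be found in expected polynomial time.
\end{theorem}

\begin{proof}
See Section \ref{sec:main}.
\end{proof}

\begin{remark}
The main term is best possible. Suppose that $2\alpha+\beta+\tau\ge d$,
and let $\mathbf c$ have weight $d$. Divide its support into sets $T$,
$T'$, $A_1$, $A_2$ of sizes at most $\tau$, $\beta$, $\alpha$, $\alpha$.
Add a uniform vector on $T$ and erase $T'$. Sending $0$ and changing it
to $\mathbf c$ on $A_1$ gives the same distribution as sending
$\mathbf c$ and changing it to $0$ on $A_2$. In one of the two cases any
decoder fails with probability at least $1/2$.
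\end{remark}

\begin{remark}
Theorem \ref{main} also applies over a fixed field. The tower of Garcia
and Stichtenoth \cite{GaS} over $\F_{q^2}$ has $n\ge(q-1)g$, so we may
take $s=q-1$. Its long codes of rate $R$ correct a fraction
$1-R-23/\ln(q-1)$ of errors with uniform nonzero values. For a fixed
error probability $0<\delta<1$, the symmetric channel on $q^2$ letters
has capacity $1-\delta-\Theta(1/\ln q)$. So the term $22n/\ln s$ cannot
be improved by more than a constant factor.
\end{remark}

\section{Proof of Proposition \ref{generic}}\label{sec:generic}

Choose a divisor $H$ over $\Fb$ of degree $2g+W$ with support disjoint
from $D$, and write $\cM^+_z=\cM^{G+H}_z$. Put
\[
\sigma^*=-m\deg G-15sn.
\]
In this section generic means generic on $T$.

\begin{lemma}\label{constant}
There are a number $\sigma\ge\sigma^*$ and a nonzero subspace
$U^+\subset M$ such that $(\cM^+_z)^{\ge\sigma}=U^+$ for all generic $z$.
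\end{lemma}

\begin{proof}
Any two generic vectors are conjugate under an automorphism of $\Omega$
over $\Fb$. Hence the slopes of $\cM^+_z$ are the same for all generic
$z$. There are at most $N$ of them. By Lemma \ref{count} the largest is
at least
\[
\sigma'=-B(\deg G+2g+W)-2gW-3sn.
\]
So one of the $N$ intervals $[\sigma'-(j+1)m,\ \sigma'-jm)$, $0\le j<N$,
contains no slope. Write it as $[\sigma-m,\sigma)$. For every generic $z$
we then have
\[
(\cM^+_z)^{\ge\sigma}=(\cM^+_z)^{\ge\sigma-m}\ne0.
\]

Let $z$ and $z'$ be generic and differ only in position $i$. By
\eqref{sandwich}, $\cM^+_z(-mP_i)\subset\cM^+_{z'}$. Now (H1) gives
\[
(\cM^+_z)^{\ge\sigma}\subset(\cM^+_{z'})^{\ge\sigma-m}
=(\cM^+_{z'})^{\ge\sigma},
\]
and by symmetry the two subspaces are equal. For arbitrary generic $z$
and $z'$, choose a generic $z''$ whose coordinates in $T$ are
algebraically independent over $\Fb(z,z')$. Changing one coordinate at a
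time, we can go from $z$ to $z''$ and from $z''$ to $z'$ through generic
vectors. So the subspace does not depend on $z$.

It remains to estimate $\sigma\ge\sigma'-mN$. From \eqref{standing},
$B\le m+3s\le s^2$ and $W\le3s^2$ we get
\[
B\deg G\le m\deg G+3sn,\qquad 2g(B+W)\le8sn,\qquad BW+mN\le sn.
\]
Hence $\sigma\ge\sigma^*$.
\end{proof}

Call a function $u\in L(H)$ \emph{admissible} if it is defined over $\Fb$
and has no zero among the $P_i$. Since $\deg H\ge2g$, this excludes
finitely many proper subspaces of $L(H)$. Define an $F$-linear map
$\rho_u:M\to M$ by the substitution
\[
Y_j\longmapsto\sum_{i=0}^j(D_x^{(j-i)}u)\,Y_i,
\]
so that $(\rho_uQ)(h)=Q(uh)$. We prove the proposition for
\[
U=\sum_{u\text{ admissible}}\rho_uU^+.
\]

\noindent Part 1. For $\lambda\in\Fb^*$, the map $\rho_\lambda$
multiplies forms of degree $b$ by $\lambda^b$. It preserves $U$, because
$\rho_\lambda\rho_u=\rho_{\lambda u}$. As $\Fb$ is infinite, $U$ is
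graded.

\medskip\noindent Part 2. Take $0\ne Q=\sum a_cY^c\in U^+$. With new
variables $Z_0,\ldots,Z_W$, let $\tilde Q(Z;Y)$ be the result of the
substitution $Y_j\mapsto\sum_iZ_{j-i}Y_i$ in $Q$. Then $\rho_uQ$ is the
value of $\tilde Q$ at $Z_j=D_x^{(j)}u$.

We claim that every coefficient of $\tilde Q$, as a polynomial in $Z$,
lies in $U$. Let $u_1,\ldots,u_r$ be a basis of $L(H)$ over $\Fb$. Take a
point $P$ outside the support of $H$ at which $x-x(P)$ is a local
parameter. Since $\deg(H-(W+1)P)=2g-1$, the Taylor coefficients of order
$0,\ldots,W$ at $P$ of a function in $L(H)$ can be prescribed
arbitrarily. So the matrix $(D_x^{(j)}u_i)$, $0\le j\le W$, has rank
$W+1$ over $F$. Let $\psi$ be an $F$-linear form on $M$ that vanishes on
$U$. The polynomial $\psi(\tilde Q)\in F[Z]$ vanishes at
$Z_j=\sum_i\xi_iD_x^{(j)}u_i$ for all $\xi\in\Fb^r$ outside finitely many
hyperplanes. It therefore vanishes there identically in $\xi$, and the
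rank condition gives $\psi(\tilde Q)=0$. This proves the claim.

Let $Y^c$ be a monomial of $Q$ of largest weight. A monomial $Y^{c'}$ of
$Q$ contributes terms $Z^{c''}Y^{c'''}$ to $\tilde Q$ with
$w(c'')+w(c''')=w(c')$. Its only term with $w(c''')=0$ is
$Z^{c'}Y_0^{|c'|}$. So the coefficient of $Z^c$ in $\tilde Q$ is exactly
$a_cY_0^{|c|}$, and $Y_0^{|c|}\in U$.

\medskip\noindent Part 3. Let $z$ be generic and $u$ admissible. The
vector $uz=(u(P_i)z_i)$ is again generic. The function $t^{v_P(H)}u$ is
regular at $P$, so by the product rule $\rho_u$ maps the lattice $M_P$
for $G+H$ into the lattice $M_P$ for $G$. By Lemma \ref{local} it maps
$M_{P_i,u(P_i)z_i}$ into $M_{P_i,z_i}$. Thus $\rho_u$ is a morphism
$\cM^+_{uz}\to\cM^G_z$. By Lemma \ref{constant}, the subbundle of
$\cM^+_{uz}$ with generic fibre $U^+$ has all slopes at least $\sigma^*$,
and $\rho_u$ maps it into $\cU_z$. By (H1), $\cU_z^{\ge\sigma^*}$
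contains $\rho_uU^+$ for every admissible $u$. Hence
$\cU_z^{\ge\sigma^*}=U$. \qed

\section{Proof of Proposition \ref{special} and Theorems \ref{main},
\ref{hermitian}}\label{sec:main}

Let $V$ be a proper subspace of $U$, and let $r=\dim U/V$. For $i\in T$,
let $\Lambda_i$ be the image of $U\cap M_{P_i}$ in $U/V$. For
$v\in\Omega$, let $c_i(v)$ be the colength in $\Lambda_i$ of the image of
$U\cap M_{P_i,v}$. By \eqref{sandwich}, $0\le c_i(v)\le mr$. Put
\[
c_i^*=\min_{v\ne0}c_i(v),\qquad
\delta_i(V,v)=\frac{\max\{0,\,c_i(v)-c_i^*\}}{mr}\in[0,1].
\]
The next lemma shows that few values $v$ make $\delta_i(V,v)$ large. The
bound does not depend on $N$, and for this reason little entropy is
needed.

\begin{lemma}\label{few}
We have $\sum_{v\in\Omega}\delta_i(V,v)\le B+1$.
\end{lemma}

\begin{proof}
Write $P=P_i$. As $U$ is graded, the map $\rho_\lambda$ that multiplies
forms of degree $b$ by $\lambda^b$ is an automorphism of $U\cap M_P$ for
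every $\lambda\in\Omega^*$. By Lemma \ref{local} it carries
$U\cap M_{P,1}$ onto $U\cap M_{P,1/\lambda}$. So $c_i(1/\lambda)$ is the
dimension of the cokernel of the map
\[
(U\cap M_{P,1})/t^m(U\cap M_P)\longrightarrow\Lambda_i/t^m\Lambda_i
\]
induced by $\rho_\lambda$. In fixed bases over $\Omega$, this is a matrix
with $mr$ rows whose entries are polynomials in $\lambda$ of degree at
most $B$. Its rank over $\Omega(\lambda)$ is $mr-c_i^*$. A nonzero minor
of that size has degree at most $Bmr$. At each $\lambda\ne0$ it vanishes
to order at least the drop in rank, which is $c_i(1/\lambda)-c_i^*$. So
the nonzero values $v$ contribute at most $B$ to the sum, and $v=0$
contributes at most $1$.
\end{proof}

We would like to apply the lemma to a term $V$ of the Harder--Narasimhan
filtration of $\cU_{\mathbf e}$. Such a term depends on $\mathbf e$. We
show that one of them is unchanged when any one block of positions is
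erased.

\begin{proof}[Proof of Proposition \ref{special}]
Put $\eta=s/m$. Since $s\ge25$, we have
\[
1/\ln s\le\eta\le1/3,\qquad (B+1)s^{-2}\le\eta.
\]
Let $l=\lfloor\eta n/N\rfloor$, so that $\eta n/(2N)\le l\le n/3$. Divide
$T$ into at most $\lceil n/l\rceil$ blocks $T_k$ of size at most $l$. Let
$\mathbf e^{(k)}$ be $\mathbf e$ with the block $T_k$ erased. With
$\sigma^*$ as in Section \ref{sec:generic}, put
\[
\sigma_j=\sigma^*-4sn-jml,\qquad
V_{j,k}=\cU_{\mathbf e^{(k)}}^{\ge\sigma_j}.
\]
Call $\mathbf e$ \emph{good} if
\begin{equation}\label{good}
\sum_{i\in T_k}\delta_i(V_{j,k},e_i)\le3\eta l
\end{equation}
for all $k$ and all $0\le j\le N$ with $V_{j,k}\ne U$.

\medskip\noindent Step 1. We bound the probability that $\mathbf e$ is
not good. Fix $j$ and $k$, and condition on the coordinates outside
$T_k$. This determines $V_{j,k}$. Reveal the coordinates in $T_k$ one at
a time. By averaging, the bound $s^{-2}$ remains valid when we condition
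on only some of the other coordinates. So by Lemma \ref{few}, each term
of \eqref{good} has conditional mean at most $\eta$. Since
$\exp(\delta)\le1+2\delta$ on $[0,1]$, the exponential of the sum has
mean at most $\exp(2\eta l)$. By Markov's inequality, \eqref{good} fails
with probability at most $\exp(-\eta l)$. The number of pairs $(j,k)$ is
at most $8N^2\ln s\le e^{11s}$, and by \eqref{standing}
\[
\eta l\ge\frac n{2N\ln^2s}\ge2e^{-6s}n\ge e^{-6s}n+11s.
\]
Hence $\mathbf e$ is good with probability at least $1-\exp(-e^{-6s}n)$.

\medskip\noindent Step 2. Let $\mathbf e$ be good. The subspaces
$\cU_{\mathbf e}^{\ge\sigma_j}$ increase with $j$ and have dimension at
most $N$. So for some $j\le N$ we have
$\cU_{\mathbf e}^{\ge\sigma_j}=\cU_{\mathbf e}^{\ge\sigma_{j+1}}$. Call
this subspace $V$. By \eqref{sandwich},
\[
\cU_{\mathbf e^{(k)}}\Bigl(-m\sum_{i\in T_k}P_i\Bigr)
\subset\cU_{\mathbf e}\subset\cU_{\mathbf e^{(k)}}.
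\]
By (H1),
$\cU_{\mathbf e}^{\ge\sigma_j}\subset V_{j,k}\subset
\cU_{\mathbf e}^{\ge\sigma_{j+1}}$. Thus $V_{j,k}=V$ for every $k$.

Suppose that $V\ne U$. Adding the inequalities \eqref{good} over the
blocks gives
\[
\sum_{i\in T}\delta_i(V,e_i)\le3\eta(n+l)\le4\eta n.
\]
Let $z$ be generic on $T$. Let $\cE_{\mathbf e}$ and $\cE_z$ be the
quotient bundles of $\cU_{\mathbf e}$ and $\cU_z$ with generic fibre
$U/V$. Their stalks differ only at the $P_i$ with $i\in T$, and
$c_i(z_i)\ge c_i^*$. By Proposition \ref{generic} and (H2),
\[
\mu(\cE_{\mathbf e})=\mu(\cE_z)-\frac1r\sum_{i\in T}
\bigl(c_i(e_i)-c_i(z_i)\bigr)\ge\sigma^*-4\eta mn=\sigma_0.
\]
But (H2) also gives $\mu(\cE_{\mathbf e})<\sigma_j\le\sigma_0$, a
contradiction. Hence $V=U$. Since $Nml\le sn$, we obtain
$\mu_{\min}(\cU_{\mathbf e})\ge\sigma_N\ge\sigma^*-5sn$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume that $\mathbf e$ satisfies the inequality of Proposition
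\ref{special}. This event does not involve $\mathbf c$ or $y$. Let
$f\in L(G)$ give the codeword $\mathbf c$, and let $D'$ be the sum of the
$\alpha$ points at which a coordinate was changed. Put
\[
j=m(\deg G+\alpha)+21sn.
\]
The number $A$ of agreements between $f$ and $y$ satisfies
\[
A\ge n-\alpha-\beta-|T|\ge\deg G+\alpha+22n/\ln s.
\]
As $22m>21s\ln s$, we have $j<mA\le mn$. So the decoder examines this
$j$.

Over $\Omega$, the bundle $\cE=\cU_{\mathbf e}(jO-mD')$ has
$\mu_{\min}(\cE)\ge sn\ge2g$. By (H3) it is generated by its global
sections. The translation $Y_i\mapsto Y_i-D_x^{(i)}f$ preserves $M$ and
every $M_P$. By Lemma \ref{local} and \eqref{sandwich}, it maps $\cE$
into $\cM^G_y(jO)$. By Proposition \ref{generic}, the stalk of $\cE$ at a
point above $\fp$ contains $Y^b$. Therefore $(Y-\bar f)^b$ is an
$\Omega$-linear combination of the values at this point of global
sections of $\cM^G_y(jO)$. These sections form the space
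$I_j\otimes_\F\Omega$, and membership in a linear span is not affected by
extending the field from $\kappa$ to $\Omega$. Hence
\[
(Y-\bar f)^b\in J_j.
\]

Let $h\in L(G)$ have at least $A$ agreements with $y$. By Lemma
\ref{vanish}, every polynomial in $J_j$ vanishes at $\bar h$. Taking
$h=f$, we see that the greatest common divisor of $J_j$ is a positive
power of $Y-\bar f$, so $f$ is recorded. For any such $h$ we get
$\bar h=\bar f$, and so $h=f$. Thus $\mathbf c$ is the unique nearest
codeword, and it is the output.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hermitian}]
Here $g=q(q-1)/2$, so \eqref{standing} holds for large $q$. Moreover
$e^{-6s}n\ge n^{1/7}$ and $d-d^*\le g\le n/\ln s$. For large $q$ we have
$23/\ln s\le24/\ln\ln n$. The first claim now follows from Theorem
\ref{main}.

For the second claim, write the curve as $w^q+w=x^{q+1}$, with origin
$P_0$ and point at infinity $P_\infty$. The differential
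$dx/(x-x^{q^2})$ has a simple pole with residue $1$ at each affine
rational point, and no other affine zero or pole. So the dual of a
one-point or two-point code is a code of the same kind. Let
$G=aP_\infty+bP_0$. Multiplying by a power of $w$ only rescales
coordinates, so we may assume $0\le b\le q$. Take $O=P_\infty$. Since
$dx$ has no affine zero, $M_P$ is spanned by the $Y^c$ at every place
other than $P_0$ and $P_\infty$. So the coefficients of the required
sections have poles only at these two points, and by the chain rule the
pole orders are polynomially bounded. Such functions are spanned by
polynomially many monomials $x^iw^k$ with $0\le i\le q$ and
$k\in\mathbb Z$. The conditions at $P_0$ and $P_\infty$ are linear
conditions on truncated Laurent series. A place of degree $n$ is found by
choosing $x\in\F_{q^{2n}}$ at random until it has degree $n$ and the
equation for $w$ is solvable. By the Hasse--Weil bound this takes $O(q)$
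trials on average.
\end{proof}

\section{Appendix}

We list the fraction of errors that can be corrected in polynomial time
for Hermitian codes of fixed rate $R$ as $q\to\infty$. The relative
minimum distance tends to $1-R$.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|c|c|c|}
\hline
Method & Error values & Radius & $R=1/4$ & $R=3/4$\\
\hline
Majority decoding \cite{FR},\cite{Duursma} & arbitrary & $(1-R)/2$ &
$0.375$ & $0.125$\\
List decoding \cite{GS} & arbitrary & $1-\sqrt R$ & $0.5$ & $0.134$\\
Power decoding \cite{PRS} & uniform & $1-\sqrt R$ & $0.5$ & $0.134$\\
Theorem \ref{hermitian} & diffuse & $1-R$ & $0.75$ & $0.25$\\
\hline
\end{tabular}
\end{center}

\begin{example}
Some assumption on the values is needed even if a list is allowed. Let
$q$ be a power of $4$ and $R=1/4$. By \cite{AGG}, the full-length
Reed--Solomon code of rate $1/4$ over $\F_{q^2}$ has
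$q^{\Omega(\log q)}$ codewords in a ball of relative radius $1/2+o(1)$.
The Hermitian code with $G=(q^3/4)P_\infty$ contains the polynomials in
$x$ of degree at most $q^2/4$, and $x$ takes each value at $q$ affine
rational points. So it has lists of the same size. For arbitrary errors,
polynomial time list decoding of this code stops at the fraction $1/2$.
Theorem \ref{hermitian} corrects any fixed fraction below $3/4$ of
diffuse errors.
\end{example}

\begin{example}
Let $q=2^\nu$, write each symbol as $2\nu$ bits in a basis over $\F_2$,
and send the bits through a binary symmetric channel with crossover
probability at most $1/2$. Condition on the set $T$ of symbols that are
hit. The error values are independent, and in general far from uniform.
The $2\nu$ patterns with a single flipped bit are equally likely, and no
pattern is more likely. So the error is $s$-diffuse for
$s=\lfloor\sqrt{2\nu}\rfloor$. By Theorem \ref{main}, a Hermitian code is
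decoded with probability tending to $1$ whenever
$|T|\le d-O(n/\ln\ln n)$.
\end{example}

\end{document}
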